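\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Preconditioning needs quadratic memory: optimal pass and sample lower bounds for linear least squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sketching solvers for Linear Least Squares (LLS) in $d$ variables store $\Theta(d^2)$ numbers, and in return converge at a rate independent of the condition number $\kappa$. We show that this much memory is essentially necessary for any improvement over unpreconditioned methods. No assumption is made on what an algorithm stores or computes. Firstly, an algorithm that makes $t$ passes over the rows with $o(d^2/t^5)$ bits of memory has worst-case relative error at least $\frac12\big(\frac{\kappa-1}{\kappa+1}\big)^t$. This is the classical LSQR bound up to a factor of four, and it also holds for $t$ rounds of communication between two machines. Secondly, we consider independent Gaussian rows with a small amount of noise. For fixed $\kappa\ge8$ and $\epsilon\le1/\kappa$, and $d\to\infty$, we give problems on which $2d$ rows determine the solution to accuracy $\epsilon$, while every algorithm with $o(d^2)$ bits needs $\Omega(d\kappa\log(1/\epsilon))$ rows. This matches the rate of accelerated stochastic gradient descent, and establishes in this regime the polynomial dependence on conditioning conjectured by Sharan, Sidford and Valiant (2019).
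\end{abstract}

\section{Introduction}

Large instances of the Linear Least Squares (LLS) problem
\begin{equation}\label{LLS}
\min_{x\in\R^d}\|Ax-b\|^2,\qquad A\in\R^{n\times d},\quad b\in\R^n,\quad n\ge d,
\end{equation}
are usually solved iteratively. Let $\kappa$ be the ratio of the extreme singular values of $A$, and let $x_*$ solve \eqref{LLS}. The iterates of LSQR \cite{PS}, or equivalently of conjugate gradients on the normal equations, satisfy
\begin{equation}\label{rate}
\|A(x_t-x_*)\|\le 2q^t\|Ax_*\|,\qquad q:=\frac{\kappa-1}{\kappa+1}.
\end{equation}
Each iteration can be carried out in one pass over the rows of $A$ while storing $\cO(d)$ numbers. Accuracy $\epsilon$ thus costs about $\frac\kappa2\log(1/\epsilon)$ passes.

Sketching removes the factor $\kappa$. One draws a random $S\in\R^{m\times n}$, factorizes $SA$, and uses the factor as a preconditioner \cite{RT,AMT}. Cartis, Fiala and Shao \cite{CFS} showed that hashing matrices $S$ with the optimal dimension $m=\cO(d)$ suffice for inputs of low coherence. It is now known that $m=\cO(d)$ suffices for all inputs \cite{CDDR}, even with only $\cO(\log d)$ nonzeros per column \cite{Hei}.

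Even a sketch of optimal dimension has $\Theta(d^2)$ entries. Practitioners therefore also use smaller preconditioners, such as incomplete factorizations, low-rank approximations and limited-memory quasi-Newton updates. In the experiments of \cite{CFS}, an incomplete factorization tends to win on well-conditioned problems and sketching on ill-conditioned ones. This raises a basic question: can any method with substantially less than $d^2$ memory improve on \eqref{rate} for all inputs? We prove that none can, and we prove a corresponding result for methods that sample rows at random.

\paragraph{Existing literature: lower bounds for restricted classes of methods}
The optimality of Krylov methods among deterministic algorithms that use only matrix-vector products goes back to Nemirovski and Yudin \cite{NY}. It has been extended to randomized algorithms in \cite{BHSW,DEM,Sha}. These results do not apply to algorithms that read the entries of $A$, as most preconditioners do. In distributed optimization, Arjevani and Shamir \cite{AS} proved the analogous bound on communication rounds under a structural assumption on the iterates. They dispensed with this assumption for a single round.

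\paragraph{Existing literature: lower bounds for limited memory}
Quadratic memory is necessary for solving \eqref{LLS} in one pass \cite{CW,DKS}. Quadratic lower bounds on total communication \cite{VWW,GLP} extend to several passes. They necessarily use condition numbers that grow with $d$, since conjugate gradients communicates only $\cO(d\kappa\log(1/\epsilon))$ numbers. Lower bounds for pointer chasing \cite{NW} do control the number of rounds, but only for messages that are shorter than the number of vertices, which here corresponds to $d$.

For a stream of independent rows, Sharan, Sidford and Valiant \cite{SSV}, building on Raz \cite{Raz}, showed that subquadratic memory forces $\Omega(d\log\log(1/\epsilon))$ samples for isotropic Gaussian rows and almost noiseless observations. They conjectured that for ill-conditioned distributions the number of samples must grow polynomially with the condition number. Strong trade-offs between memory and oracle calls are known for nonsmooth convex problems \cite{MSSV,Bla}, but the hard instances there are not quadratic.

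\paragraph{Summary of contributions}
The following bounds hold for arbitrary randomized algorithms with unlimited computing time.
\begin{itemize}
\item The rate \eqref{rate} is optimal, including the value of $q$, among all $t$-pass algorithms with $o(d^2/t^5)$ bits of memory (Theorem \ref{thm:pass}). The same proof bounds the rounds of a two-machine protocol, with a limit on message length in place of the structural assumption of \cite{AS}.
\item For independent Gaussian rows, we prove a higher-order van Trees inequality for algorithms with $o(d^2)$ bits of memory (Theorem \ref{thm:sample}). It implies that such algorithms need $\Omega(d\kappa\log(1/\epsilon))$ rows on problems for which $2d$ rows otherwise suffice (Corollary \ref{cor:sample}).
\end{itemize}
To our knowledge, neither bound was known even for memory $d^{1.01}$.

\paragraph{Structure of the paper}
Section 2 defines the models and collects the tools we use. Section 3 treats passes and communication rounds, and Section 4 treats sampled rows. Two elementary computations are deferred to the appendix.

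We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the Frobenius and nuclear norms, and $\|x\|_\Sigma=(x^T\Sigma x)^{1/2}$. Logarithms are natural. A standard Gaussian matrix or vector has independent $N(0,1)$ entries.

\section{Technical Background}

\subsection{Algorithms with bounded memory}

\begin{definition}[Pass algorithm]
A $t$-pass algorithm with $M$ bits of memory reads the rows $(a_i,b_i)$ of $(A\;\,b)$ in their given order, $t$ times. Its state lies in $\{0,1\}^M$. After each row, the new state is an arbitrary measurable function of the old state, the row and the current time. The output $x\in\R^d$ is an arbitrary function of the final state.
\end{definition}

\begin{definition}[Two-machine protocol]
In a $t$-round protocol with $M$-bit messages, the rows are split between two machines. In each round, each machine announces $M$ bits that depend on its own rows and on the earlier rounds. The output is an arbitrary function of all the messages.
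\end{definition}

In both models, all functions may also depend on a random seed, which is not charged to the memory. Our lower bounds are for random inputs, so by averaging we may fix the seed. All proofs therefore consider deterministic algorithms.

\subsection{Generic properties of messages}

The first lemma is the rectangle property of communication protocols.

\begin{lemma}\label{lem:rect}
Consider finitely many independent random inputs. Let $O_1,O_2,\dots$ be a finite sequence in which each $O_i$ is a function of $O_1,\dots,O_{i-1}$ and of one input, specified in advance. Then the inputs are independent given $O_1,\dots,O_i$. Moreover, revealing $O_i$ changes the conditional law of the specified input only.
\end{lemma}

\begin{proof}
Conditioning a product measure on a function of one coordinate changes only the factor of that coordinate. Apply this inductively.
\end{proof}

Let $\cW$ be the quadratic Wasserstein distance, taken with respect to $\|\cdot\|$ for vectors and $\|\cdot\|_F$ for matrices. The next lemma says that a short message cannot move a random rotation far from the Haar measure. It follows from the Ricci curvature bound $(p-2)/4$ for $SO(p)$ \cite[Appendix F]{AGZ}, the Bakry--\'Emery criterion, and the theorem of Otto and Villani \cite{OV}.

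\begin{lemma}[Transport inequality]\label{lem:T2}
For $p\ge3$, every probability measure $\beta$ on $SO(p)$ satisfies
\[
\cW(\beta,\mathrm{Haar})^2\le\frac{8}{p-2}\,\mathrm{KL}(\beta\,\|\,\mathrm{Haar}).
\]
\end{lemma}

\subsection{Wishart matrices and Chebyshev polynomials}

For $\rho>0$, let $\mu_\rho$ be the semicircle law with mean $\rho+1$ and variance $\rho$. The Marchenko--Pastur law $\nu_\rho$ is the probability measure determined by $\lambda\,d\nu_\rho(\lambda)=\rho\,d\mu_\rho(\lambda)$. We call a sequence of random variables, indexed by $d$, \emph{tame} if it is bounded in $L^p$ for every finite $p$. Products of tame sequences are tame. A tame sequence that tends to zero in probability also tends to zero in $L^1$.

\begin{lemma}[see \cite{BS}]\label{lem:MP}
Let $H\in\R^{N\times d}$ be standard Gaussian with $N/d\to\rho>0$, and let $V=H^TH/d$. Then $\|V\|$ is tame, and $\frac1d\tr F(V)\to\int F\,d\nu_\rho$ in probability for every polynomial $F$. If $\rho>1$, the extreme eigenvalues of $V$ tend to $(\sqrt\rho\pm1)^2$ in probability.
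\end{lemma}

The monic orthogonal polynomials of $\mu_\rho$ are rescaled Chebyshev polynomials of the second kind:
\begin{equation}\label{rec}
P^\rho_{-1}=0,\quad P^\rho_0=1,\quad P^\rho_{k+1}(z)=(z-\rho-1)P^\rho_k(z)-\rho P^\rho_{k-1}(z).
\end{equation}
They satisfy $\int (P^\rho_k)^2d\mu_\rho=\rho^k$. For a polynomial $F$, define
\[
(\cK_\rho F)(z):=\int\frac{\lambda F(\lambda)-zF(z)}{\lambda-z}\,d\nu_\rho(\lambda).
\]
Thus $\cK_\rho$ maps $z^m$ to $\sum_{i=0}^m z^{m-i}\int\lambda^i\,d\nu_\rho$. The following identities are proved in the appendix.

\begin{lemma}\label{lem:poly}
For all $k\ge0$,
\[
(z-\rho)P^\rho_k-\cK_\rho P^\rho_k=P^\rho_{k+1},\qquad \int P_k^\rho\,d\nu_\rho=(-1)^k,\qquad \int (P_k^\rho)^2\,d\nu_\rho=\sum_{j=0}^k\rho^j.
\]
\end{lemma}

\section{The rate of LSQR is optimal below quadratic memory}

Our first result shows that a pass over the data is worth one Krylov iteration and no more.

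\begin{theorem}\label{thm:pass}
Let $\kappa>1$, $q=(\kappa-1)/(\kappa+1)$, $t\ge1$ and $M\ge d$. There is a distribution of systems $Ax_*=b$, with $A\in\R^{d\times d}$ of condition number at most $\kappa$, such that the output $x$ of every $t$-pass algorithm with $M$ bits of memory satisfies
\begin{equation}\label{main1}
\P\left(\min\left\{\frac{\|Ax-b\|}{\|b\|},\frac{\|x-x_*\|}{\|x_*\|}\right\}\le\frac{q^t}{2}\right)\le\frac{3100\,t^5M}{d^2}.
\end{equation}
For a fixed split of the rows, \eqref{main1} also holds for every $t$-round protocol with $M$-bit messages.
\end{theorem}

The hard instance is the usual bidiagonal chain, with each scalar link replaced by a random rotation. Let $U_0,\dots,U_t$ be independent Haar matrices in $SO(p)$, and put
\[
v_0=U_0e_1,\qquad v_j=U_jv_{j-1}\quad(1\le j\le t),\qquad \zeta=\sqrt{1-q^2}.
\]
The unknown consists of blocks $x_0,\dots,x_t\in\R^p$, and the blocks of equations are
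\begin{equation}\label{inst}
\zeta x_0=v_0,\qquad x_j-qU_jx_{j-1}=0\quad(0<j<t),\qquad \zeta x_t-qU_tx_{t-1}=0.
\end{equation}
Block $j$ of the equations depends on $U_j$ only. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:inst}
The singular values of the matrix of \eqref{inst} lie in $[1-q,1+q]$. For every $x$, both relative errors in \eqref{main1} are at least $\|\zeta^2x_t-q^tv_t\|$.
\end{lemma}

It remains to show that $v_t$ is hard to find. As in Nisan and Wigderson \cite{NW}, we reveal one more element of the chain in each phase of the computation. Here, however, a short message already changes the law of $v_j$ almost completely in total variation. We use the Wasserstein distance instead, because rotations do not expand it.

\begin{lemma}\label{lem:chain}
Let $p\ge4$, and distribute $U_0,\dots,U_t$ among players so that consecutive matrices have different owners. The players broadcast messages in a fixed order, and each sends at most $L$ bits in total. Suppose the sequence of messages can be cut into consecutive phases $\Pi_0,\dots,\Pi_t$ such that the owner of $U_j$ is silent during $\Pi_j$. Then every function $y\in\R^p$ of the messages satisfies
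\[
\P\big(\|y-v_t\|\le\tfrac12\big)\le\frac{192\,t^2L}{p^2}+\frac3p.
\]
\end{lemma}

\begin{proof}
Reveal $\Pi_0,v_0,\Pi_1,v_1,\dots$ in this order. Each message and each $v_j$ is a function of earlier items and of one player's input, so Lemma \ref{lem:rect} applies. Let $\cF_j$ consist of all items revealed before $v_j$. Let $\alpha_j$ be the law of $v_j$ given $\cF_j$, let $\omega$ be the uniform measure on the unit sphere of $\R^p$, and put
\[
\Delta_j^2:=\E\,\cW(\alpha_j,\omega)^2.
\]
The owner of $U_0$ is silent during $\Pi_0$, so $\Delta_0=0$.

Fix $j<t$, and let $\beta$ be the law of $U_{j+1}$ given $\cF_j$. The items $v_j$ and $\Pi_{j+1}$ come from players other than the owner of $U_{j+1}$. Hence $\beta$ is also the law of $U_{j+1}$ given $\cF_{j+1}$. For a unit vector $v$, let $f(v)$ be the distance $\cW$ between $\omega$ and the law of $Uv$, where $U\sim\beta$. Then
\[
\cW(\alpha_{j+1},\omega)=f(v_j),
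\]
and the function $f$ is determined by $\cF_j$. It is $1$-Lipschitz because $U$ is an isometry. Consequently,
\[
\|f\|_{L^2(\alpha_j)}\le\|f\|_{L^2(\omega)}+\cW(\alpha_j,\omega).
\]
Couple $U\sim\beta$ optimally with a Haar matrix $U'$. Since $U'v\sim\omega$, we have $f(v)^2\le\E\|(U-U')v\|^2$. Averaging over $v\sim\omega$ gives $\|f\|_{L^2(\omega)}^2\le\cW(\beta,\mathrm{Haar})^2/p$.

The items in $\cF_j$ are determined by the matrices other than $U_{j+1}$, which are independent of it, together with the at most $L$ bits sent by its owner. Therefore
\[
\E\,\mathrm{KL}(\beta\,\|\,\mathrm{Haar})=I(U_{j+1};\cF_j)\le L\log2,
\]
where $I$ denotes mutual information. Lemma \ref{lem:T2} and Minkowski's inequality now give
\[
\Delta_{j+1}\le\Delta_j+\sqrt{\frac{8L\log2}{p(p-2)}}\le\Delta_j+\frac{\sqrt{12L}}{p}.
\]
Thus $\Delta_t^2\le12t^2L/p^2$.

Finally, couple $v_t$ optimally, given $\cF_t$, with $z\sim\omega$. Then $z$ is independent of $\cF_t$, which determines $y$. If $\|y-v_t\|\le1/2$, then either $\|v_t-z\|\ge1/4$ or $\|y-z\|\le3/4$. The first event has probability at most $16\Delta_t^2$. The second implies $\la z,y/\|y\|\ra^2\ge7/16$, which has probability at most $16/(7p)$ by Markov's inequality.
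\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pass}]
We may assume $d\ge3100t^5$, since otherwise the right side of \eqref{main1} exceeds one. Take $p=\lfloor d/(t+1)\rfloor$, so that $p\ge d/(4t)\ge4$. Use the system \eqref{inst}, and append to block $0$ equations that set any remaining unknowns to zero. This adds singular values equal to one and preserves Lemma \ref{lem:inst}. The condition number is at most $(1+q)/(1-q)=\kappa$.

For a pass algorithm, list the blocks of equations in the order $t,t-1,\dots,0$, and give each block to its own player. In every pass, each player runs the algorithm on its block and broadcasts the resulting state. Let $\Pi_j$ consist of the messages of players $j-1,\dots,0$ in pass $j$, followed by those of players $t,\dots,j+1$ in pass $j+1$. Passes $0$ and $t+1$ are empty. These phases cover all messages in order, and player $j$ is silent during $\Pi_j$.

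For two machines, give the even blocks to one and the odd blocks to the other. Let $\Pi_j$ consist of the messages sent in rounds $j$ and $j+1$ by the machine that does not own $U_j$. Again the phases cover all messages, in an order compatible with the rounds.

In both cases Lemma \ref{lem:chain} applies with $L=tM$ and $y=\zeta^2x_t/q^t$. By Lemma \ref{lem:inst}, the probability in \eqref{main1} is at most
\[
\frac{192\,t^3M}{p^2}+\frac3p\le\frac{3072\,t^5M}{d^2}+\frac{12t}{d}\le\frac{3100\,t^5M}{d^2}.\qedhere
\]
\end{proof}

\begin{remark}
The instance can be made arbitrarily overdetermined by replacing each row with $\ell$ consecutive copies, scaled by $\ell^{-1/2}$. This changes neither the singular values nor the errors.
\end{remark}

\paragraph{Comparison with Krylov methods}
Chebyshev iteration on the normal equations, given the interval containing the singular values, makes both relative errors at most $2q^t$ in $t$ passes. LSQR attains \eqref{rate} with one further pass. Since $\log(1/q)\le2/(\kappa-1)$, Theorem \ref{thm:pass} shows that reaching accuracy $\epsilon$ with probability $1/2$ takes at least
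\begin{equation}\label{passes}
\min\left\{\frac{\kappa-1}{2}\log\frac1{2\epsilon},\ \frac16\Big(\frac{d^2}{M}\Big)^{1/5}\right\}
\end{equation}
passes or rounds. When the first term is the smaller one, the leading constant is optimal for large $\kappa$ and small $\epsilon$.

\paragraph{Comparison with sketching}
With a sketch of $m=\cO(d)$ rows, the framework of \cite[Algorithm 1]{CFS} needs $\cO(\log(1/\epsilon))$ passes for every $\kappa$. Suppose instead that only $m=d^{1-\delta}$ rows are kept, with $\delta>0$ fixed and entries of $\cO(\log d)$ bits. Then for up to $d^{\delta/6}$ passes, the worst-case error remains within a constant factor of \eqref{rate}. This holds however the sketch is chosen, updated or used, and it holds for any other stored object of that size.

\section{Lower bounds for randomly sampled rows}

Theorem \ref{thm:pass} presents the rows in an unfavourable order. We now remove this feature, and consider independent rows
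\begin{equation}\label{model}
a_i\sim N(0,\Sigma),\qquad b_i=\la a_i,x_*\ra+\sigma\xi_i,\qquad \xi_i\sim N(0,1),
\end{equation}
with $\xi_i$ independent of $a_i$. The rows of a Gaussian sketch of a fixed LLS problem have exactly this form. The condition number $\kappa$ is now the square root of that of $\Sigma$, and $\|x-x_*\|_\Sigma^2$ is the excess expected squared residual of $x$.

\subsection{A van Trees inequality for bounded memory}

Fix $r>1$, let $N=\lceil rd\rceil$, and draw the unknown parameters as
\begin{equation}\label{prior}
\Sigma=H^TH/d,\quad H\in\R^{N\times d}\text{ standard Gaussian},\qquad x_*\mid\Sigma\sim N(0,\Sigma^{-1}/d).
\end{equation}
As $d\to\infty$, we have $\|x_*\|_\Sigma\to1$ and, by Lemma \ref{lem:MP}, $\kappa\to(\sqrt r+1)^2/(r-1)$ in probability.

\begin{theorem}\label{thm:sample}
Fix $r>1$, $\gamma,\sigma,\epsilon>0$ and an integer $k\ge0$. Along a sequence $d\to\infty$, consider one-pass algorithms with $M=o(d^2)$ bits of memory that read at most $\gamma d$ rows from \eqref{model}--\eqref{prior}. Their outputs satisfy
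\begin{equation}\label{main2}
\limsup_{d\to\infty}\P\big(\|x-x_*\|_\Sigma\le\epsilon\big)\le\epsilon^2K,\qquad K:=\sum_{j=0}^kr^j+\frac{\gamma^{k+1}}{(k+1)!\,\sigma^2}.
\end{equation}
\end{theorem}

The case $k=0$ is a form of the van Trees inequality \cite{GL}, and does not use the memory bound. The cases $k\ge1$ involve higher derivatives of the likelihood, in the spirit of Bhattacharyya \cite{Bha}. The memory bound is responsible for the factorial in $K$, and this has the following consequence.

\begin{corollary}\label{cor:sample}
Let $\kappa\ge8$, $0<\epsilon\le1/\kappa$ and $\sigma=\epsilon/2$. There are $c>0$ and $d_0$, depending on $\kappa$ and $\epsilon$, such that for $d\ge d_0$ the following hold for \eqref{model}--\eqref{prior} with $r=1+8/\kappa$.
\begin{itemize}
\item[(i)] With probability at least $0.99$, the condition number is at most $\kappa$ and the LLS solution of the first $2d$ rows satisfies $\|x-x_*\|_\Sigma\le\epsilon$.
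\item[(ii)] Every one-pass algorithm with at most $cd^2$ bits that reads at most $\frac1{300}d\kappa\log(1/\epsilon)$ rows satisfies $\|x-x_*\|_\Sigma\le\epsilon$ with probability at most $1/4$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) As $r\le2$, the limiting condition number is at most $(1+\sqrt2)^2\kappa/8<\kappa$. The squared error of the LLS solution of $2d$ rows is distributed as $\sigma^2\chi^2_d/\chi^2_{d+1}$, with independent numerator and denominator. It tends to $\epsilon^2/4$ in probability.

(ii) Put $\ell=k+1=\lfloor\frac\kappa8\log(1/\epsilon)\rfloor$ and $\gamma=\ell/(8e)$. Then $\ell\ge2$, so $\ell\ge\frac\kappa{12}\log(1/\epsilon)$ and $\gamma\ge\frac\kappa{300}\log(1/\epsilon)$. Moreover,
\[
\epsilon^2\sum_{j=0}^kr^j\le\frac{\epsilon^2\kappa}{8}e^{8\ell/\kappa}\le\frac18,\qquad
\frac{\epsilon^2\gamma^\ell}{\ell!\,\sigma^2}\le4\Big(\frac{e\gamma}{\ell}\Big)^\ell\le\frac1{16}.
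\]
Hence $\epsilon^2K\le3/16$. If no suitable $c$ and $d_0$ existed, there would be a sequence of algorithms with $d\to\infty$, $M=o(d^2)$ and success probability above $1/4$, contradicting Theorem \ref{thm:sample}.
\end{proof}

The proof of Theorem \ref{thm:sample} has two parts. Section \ref{sec:ibp} shows that any accurate estimator has an error that correlates with a certain polynomial in the rows. Section \ref{sec:mem} shows that an algorithm with bounded memory can correlate only with those terms of the polynomial whose factors occur in the order of arrival.

\subsection{Two integration by parts identities}\label{sec:ibp}

Let $n/d\to\gamma$. Put $G=O\Sigma^{1/2}$, where $O$ is an independent Haar orthogonal matrix, and $h=Gx_*$. The data can then be written as
\[
A=\Gamma G,\qquad b=\Gamma h+\sigma\xi,
\]
where $\Gamma\in\R^{n\times d}$ and $\xi\in\R^n$ are standard Gaussian. The variables $G,h,\Gamma,\xi$ are independent. By the formula for the Wishart density, their joint density is proportional to
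\begin{equation}\label{dens}
|\det G|^{N-d}\exp\Big(-\tfrac d2\|G\|_F^2-\tfrac d2\|h\|^2-\tfrac12\|\Gamma\|_F^2-\tfrac12\|\xi\|^2\Big).
\end{equation}
Define
\[
X=GG^T,\qquad Y=\frac{\Gamma^T\Gamma}{d},\qquad w=\frac{\Gamma^T\xi}{\sigma d},\qquad u=h-Gx.
\]
Then $\|u\|=\|x-x_*\|_\Sigma$, the matrix $X$ has the same spectrum as $\Sigma$, and $\|X\|$, $\|Y\|$, $\|h\|$, $\|w\|$ are tame. Fix $\epsilon'>\epsilon$ and a smooth function $\phi:\R\to[0,1]$ that equals one on $[0,\epsilon^2]$ and zero on $[\epsilon'^2,\infty)$. Put
\[
\chi=\phi(\|u\|^2),\qquad \bar u=\chi u,\qquad\text{so that}\qquad\|\bar u\|^2\le\epsilon'^2\chi.
\]

\begin{lemma}\label{lem:ibp}
For any estimator $x=x(A,b)$ with finitely many values,
\[
(-1)^k\,\E\chi=\E\la\bar u,\;P^r_k(X)h-P^\gamma_k(Y)w\ra+o(1).
\]
\end{lemma}

\begin{proof}
We use two families of transformations of $(G,h,\Gamma,\xi)$ that leave $(A,b)$, and hence $x$, unchanged. For each we differentiate the change of variables formula at the identity. This is legitimate because $x$ is bounded and constant along the transformations, the test functions and their derivatives have polynomial growth, and \eqref{dens} has Gaussian tails.

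\emph{Step 1: translations.} Consider $h\mapsto h+\theta e_\alpha$, $\xi\mapsto\xi-\theta\Gamma e_\alpha/\sigma$, and let $\cD_\alpha$ be the derivative at $\theta=0$. The Jacobian is one, so \eqref{dens} gives
\[
\E[\cD_\alpha f]=d\,\E[f\cdot(h-w)_\alpha].
\]
Here $X$ is unchanged and $\cD_\alpha u=e_\alpha$. Take $f=(P^r_k(X)\bar u)_\alpha$, sum over $\alpha$ and divide by $d$. We obtain
\[
\E\la\bar u,P_k^r(X)(h-w)\ra=\E\Big[\chi\,\frac{\tr P_k^r(X)}{d}\Big]+\frac2d\,\E\big[\phi'(\|u\|^2)\la u,P_k^r(X)u\ra\big].
\]
By Lemmas \ref{lem:MP} and \ref{lem:poly}, the right side equals $(-1)^k\E\chi+o(1)$. It remains to prove that
\begin{equation}\label{swap}
\E\la\bar u,P^r_k(X)w\ra=\E\la\bar u,P^\gamma_k(Y)w\ra+o(1).
\end{equation}

\emph{Step 2: changes of basis.} For invertible $Q$, consider $(G,h,\Gamma,\xi)\mapsto(QG,Qh,\Gamma Q^{-1},\xi)$, whose Jacobian is $|\det Q|^{d+1-n}$. Let $\cD_{\alpha\beta}$ be the derivative at $Q=I$ in the direction $E=e_\alpha e_\beta^T$. Now \eqref{dens} gives
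\begin{equation}\label{stein}
\E[\cD_{\alpha\beta}f]=d\,\E[f\,\Lambda_{\alpha\beta}],\qquad \Lambda:=X+hh^T-Y-\frac{N+1-n}{d}I.
\end{equation}
The derivatives of our variables are
\[
\cD_{\alpha\beta}u=Eu,\qquad \cD_{\alpha\beta}X=EX+XE^T,\qquad \cD_{\alpha\beta}w=-E^Tw,\qquad \cD_{\alpha\beta}Y=-E^TY-YE.
\]
Take $f_{\alpha\beta}=(X^m\bar u)_\alpha(Y^lw)_\beta$, apply the product rule, and sum over $\alpha$ and $\beta$. The terms $EX$ and $Eu$ contribute
\[
\sum_{i=0}^m\tr(X^i)\,\la X^{m-i}\bar u,Y^lw\ra,
\]
and the terms $-E^TY$ and $-E^Tw$ contribute
\[
-\sum_{i=0}^l\tr(Y^i)\,\la X^m\bar u,Y^{l-i}w\ra.
\]
The terms $XE^T$ and $-YE$ together contribute $(m-l)\la X^m\bar u,Y^lw\ra$. The derivative of $\chi$ contributes $2\phi'(\|u\|^2)\la u,X^mu\ra\la u,Y^lw\ra$. These last two expressions are tame, so they are negligible after division by $d$.

By linearity and Lemma \ref{lem:MP}, for all polynomials $F$ and $R$, equation \eqref{stein} becomes
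\[
\E\la(\cK_rF)(X)\bar u,R(Y)w\ra-\E\la F(X)\bar u,(\cK_\gamma R)(Y)w\ra=\E\la F(X)\bar u,\Lambda R(Y)w\ra+o(1).
\]
The part $hh^T$ of $\Lambda$ is negligible, since $h$ is independent of $(Y,w)$ and so
\[
\E\la h,R(Y)w\ra^2=\frac1d\,\E\|R(Y)w\|^2\to0.
\]
The rest of $\Lambda$ is $(X-rI)-(Y-\gamma I)+o(1)I$. Choose $F=P^r_i$ and $R=P^\gamma_j$. The first identity of Lemma \ref{lem:poly} then gives
\[
\E\la P^r_{i+1}(X)\bar u,P^\gamma_j(Y)w\ra=\E\la P^r_i(X)\bar u,P^\gamma_{j+1}(Y)w\ra+o(1).
\]
Applying this $k$ times proves \eqref{swap}.
\end{proof}

\subsection{The effect of bounded memory}\label{sec:mem}

Fix an integer $T>k$. By appending rows that the algorithm ignores, we may assume that $n=T\lceil\gamma d/T\rceil$. Cut the rows into $T$ consecutive windows $(\Gamma_i,\xi_i)$ of $\eta d$ rows each, so that $\eta\to\gamma/T$. Put
\[
Z_i=\frac{\Gamma_i^T\Gamma_i}{d}-\eta I,\qquad w_i=\frac{\Gamma_i^T\xi_i}{\sigma d}.
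\]
These have mean zero, and their entries satisfy
\begin{equation}\label{cov}
\E (Z_i)_{ab}(Z_i)_{ce}=\frac\eta d(\delta_{ac}\delta_{be}+\delta_{ae}\delta_{bc}),\qquad \E(w_i)_a(w_i)_b=\frac{\eta\,\delta_{ab}}{\sigma^2d},\qquad \E(Z_i)_{ab}(w_i)_c=0.
\end{equation}
A \emph{word} is a sequence $\mathbf i=(i_0,\dots,i_k)$ of distinct windows. With it we associate the vector
\[
C_{\mathbf i}:=Z_{i_k}\cdots Z_{i_1}w_{i_0}.
\]
By \eqref{cov}, $\E\|C_{\mathbf i}\|^2=\eta^{k+1}(1+1/d)^k/\sigma^2$. Each $C_{\mathbf i}$ has mean zero with respect to each of its windows separately. In particular, words that use different sets of windows give vectors that are orthogonal in $L^2$.

\begin{lemma}\label{lem:words}
Let $C$ be the sum of $C_{\mathbf i}$ over all words. Then
\[
\limsup_{d\to\infty}\E\|P^\gamma_k(Y)w-C\|^2\le\delta_T^2:=\frac{\gamma^{k+1}}{\sigma^2}\Big(1-\frac{T(T-1)\cdots(T-k)}{T^{k+1}}\Big).
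\]
\end{lemma}

\begin{proof}
Substitute $Y=\sum_iZ_i+(n/d)I$ and $w=\sum_iw_i$, and expand. As $P_k^\gamma$ is monic of degree $k$, the difference $P^\gamma_k(Y)w-C$ is a sum of terms that each depend on at most $k$ windows. It is therefore orthogonal to every $C_{\mathbf i}$, and
\[
\E\|P^\gamma_k(Y)w-C\|^2=\E\|P^\gamma_k(Y)w\|^2-\E\|C\|^2.
\]
Given $\Gamma$, we have $w\sim N(0,Y/(\sigma^2d))$. So the first term on the right tends to
\[
\sigma^{-2}\int\lambda\,(P_k^\gamma)^2\,d\nu_\gamma=\gamma^{k+1}/\sigma^2.
\]
All the moments in \eqref{cov} are nonnegative, so $\E\la C_{\mathbf i},C_{\mathbf j}\ra\ge0$ for all words $\mathbf i,\mathbf j$. Hence $\E\|C\|^2\ge T(T-1)\cdots(T-k)\,\eta^{k+1}/\sigma^2$.
\end{proof}

The next lemma is the only place where the memory bound is used.

\begin{lemma}\label{lem:order}
If $M=o(d^2)$ and the word $\mathbf i$ is not increasing, then $\E\la\bar u,C_{\mathbf i}\ra\to0$.
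\end{lemma}

\begin{proof}
Let $\cH_i$ consist of $G$, $h$ and the states of the algorithm at the ends of windows $1,\dots,i$. The state after window $i$ is a function of $\cH_{i-1}$ and $(\Gamma_i,\xi_i)$, and $\bar u$ is a function of $\cH_T$. By Lemma \ref{lem:rect}, window $i$ is independent of $\cH_{i-1}$. The same lemma shows that the windows are independent given $\cH_T$, and that window $i$ has the same law given $\cH_T$ as given $\cH_i$. Therefore
\begin{equation}\label{factor}
\E\la\bar u,C_{\mathbf i}\ra=\E\la\bar u,\bar Z_{i_k}\cdots\bar Z_{i_1}\bar w_{i_0}\ra,\qquad \bar Z_i:=\E[Z_i\mid\cH_i],\quad\bar w_i:=\E[w_i\mid\cH_i].
\end{equation}
By Jensen's inequality, $\|\bar Z_i\|$ and $\|\bar w_i\|$ are tame.

We first show that
\begin{equation}\label{lowrank}
\|\bar Z_i\|_F^2/d\to0\quad\text{in probability}.
\end{equation}
Let $0<\theta\le1/4$, and let $J$ be a fixed symmetric matrix with eigenvalues $\pm1$. Then $d\tr(JZ_i)$ is a sum of $\eta d^2$ independent variables of the form $\pm(\chi_1^2-1)$, and so
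\[
\log\E e^{\theta d\tr(JZ_i)}\le2\theta^2\eta d^2.
\]
Condition on $\cH_{i-1}$, and consider a state after window $i$ that has conditional probability $\pi>0$. For this state, choose $J$ with $\tr(J\bar Z_i)=\|\bar Z_i\|_*$. Jensen's inequality gives
\[
\theta d\,\|\bar Z_i\|_*\le\log(1/\pi)+2\theta^2\eta d^2.
\]
There are at most $2^M$ states, so $\E\log(1/\pi)\le M$. Hence
\[
\E\|\bar Z_i\|_*/d\le M/(\theta d^2)+2\theta\eta.
\]
Letting $d\to\infty$ and then $\theta\to0$ shows that the left side tends to zero. Since $\|\bar Z_i\|_F^2\le\|\bar Z_i\|\,\|\bar Z_i\|_*$, this proves \eqref{lowrank}.

Now let $j$ be the position of the first descent of the word, so that $i_0<\dots<i_j$ and $i_{j+1}<i_j$. Write $i=i_j$ and $B=\bar Z_{i_{j+1}}$. The matrix $B$ is determined by $\cH_{i-1}$. If $j\ge1$, so is the vector $v=\bar Z_{i_{j-1}}\cdots\bar Z_{i_1}\bar w_{i_0}$. Jensen's inequality and \eqref{cov} then give
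\[
\E\big[\|B\bar Z_iv\|^2\mid\cH_{i-1}\big]\le\E\big[\|BZ_iv\|^2\mid\cH_{i-1}\big]\le\frac{2\eta}{d}\|B\|_F^2\|v\|^2.
\]
If $j=0$, we have in the same way $\E[\|B\bar w_i\|^2\mid\cH_{i-1}]\le\eta\|B\|_F^2/(\sigma^2d)$.

In both cases, \eqref{lowrank} shows that $\bar Z_{i_{j+1}}\cdots\bar Z_{i_1}\bar w_{i_0}$ tends to zero in probability. All the factors in \eqref{factor} have tame norms, so the expectation there tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sample}]
Let $C^\uparrow$ be the sum of $C_{\mathbf i}$ over the increasing words. The number of words does not depend on $d$, so Lemmas \ref{lem:ibp}, \ref{lem:words} and \ref{lem:order} give
\[
\E\chi\le\big|\E\la\bar u,\;P^r_k(X)h-C^\uparrow\ra\big|+\epsilon'\delta_T+o(1).
\]
The vectors $P_k^r(X)h$ and $C^\uparrow$ are independent and have mean zero. Distinct increasing words use distinct sets of windows, so their vectors are orthogonal. Using Lemmas \ref{lem:MP} and \ref{lem:poly}, we find
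\[
\E\|P^r_k(X)h-C^\uparrow\|^2=\frac{\E\tr P^r_k(X)^2}{d}+\binom T{k+1}\frac{\eta^{k+1}(1+1/d)^k}{\sigma^2}\le K+o(1).
\]
Also $\E\|\bar u\|^2\le\epsilon'^2\E\chi$. By the Cauchy--Schwarz inequality, $\psi:=\limsup_d\E\chi$ satisfies
\[
\psi\le\epsilon'\sqrt{\psi K}+\epsilon'\delta_T.
\]
The number $\psi$ does not depend on $T$, and $\delta_T\to0$ as $T\to\infty$. Thus $\psi\le\epsilon'^2K$. Since $\P(\|u\|\le\epsilon)\le\E\chi$, letting $\epsilon'$ decrease to $\epsilon$ proves \eqref{main2}.
\end{proof}

\paragraph{Comparison with stochastic gradient methods}
In the setting of Corollary \ref{cor:sample}, the accelerated method of Jain et al.\ \cite{JKKNS} stores $\cO(d)$ numbers and reaches accuracy $\epsilon$ with $\cO(d\kappa\log(d\kappa/\epsilon))$ rows. Its convergence rate is therefore optimal, up to a constant factor, among all algorithms with $o(d^2)$ bits of memory. Table \ref{tab} collects the bounds.

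\begin{table}[h]
\centering
\caption{Cost of reaching accuracy $\epsilon\le1/\kappa$, for fixed $\kappa\ge8$ and large $d$.}\label{tab}
\begin{tabular}{|l|c|c|}
\hline
Memory & Passes & Sampled rows ($\sigma=\epsilon/2$)\\ \hline
$\cO(d)$ numbers & $\cO(\kappa\log(1/\epsilon))$ & $\cO(d\kappa\log(d\kappa/\epsilon))$\\ \hline
$o(d^2)$ bits (this paper) & $\Omega(\kappa\log(1/\epsilon))$ & $\Omega(d\kappa\log(1/\epsilon))$\\ \hline
$\cO(d^2)$ numbers & $\cO(\log(1/\epsilon))$ by sketching, or $1$ via $A^TA$ & $2d$\\ \hline
\end{tabular}
\end{table}

\paragraph{What remains open}
The exponent $1/5$ in \eqref{passes} is unlikely to be sharp, and we expect the second term to be of order $d^2/M$ up to logarithms. Theorem \ref{thm:sample} is asymptotic, and we have not shown that the constant $c$ in Corollary \ref{cor:sample} is polynomial in $1/\kappa$. The noise must also be positive and independent of $d$. It can be very small: taking $\sigma=\epsilon^\kappa$ in the proof of the corollary changes only the absolute constant $1/300$. But our argument does not cover the essentially noiseless observations considered in \cite{SSV}. Finally, our hard instances are too large to be stored, so the results say nothing about matrices sparse enough to fit in memory.

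\appendix
\section{Additional proofs}

\subsection{Proof of results in Section 2}

\begin{proof}[Proof of Lemma \ref{lem:poly}]
We omit the index $\rho$. Put
\[
D_k(z)=\int\frac{P_k(\lambda)-P_k(z)}{\lambda-z}\,d\mu(\lambda).
\]
Then $D_0=0$ and $D_1=1$. Since $\int P_k\,d\mu=0$ for $k\ge1$, the $D_k$ obey the recurrence \eqref{rec}. Hence $D_k=P_{k-1}$. Using $\lambda\,d\nu=\rho\,d\mu$, we get
\[
\cK P_k=P_k+\rho D_k=P_k+\rho P_{k-1},
\]
and the first identity follows from \eqref{rec}.

Let $s_k=\sum_{j=0}^k\rho^j$ and $s_{-1}=0$. By induction, $P_k(0)=(-1)^ks_k$. Therefore
\[
\int P_k\,d\nu=(\cK P_k)(0)=(-1)^k(s_k-\rho s_{k-1})=(-1)^k.
\]
Finally, write $P_k(\lambda)=P_k(0)+\lambda R(\lambda)$ with $\deg R<k$. By orthogonality,
\[
\int P_k^2\,d\nu=P_k(0)\int P_k\,d\nu+\rho\int P_kR\,d\mu=s_k.\qedhere
\]
\end{proof}

\subsection{Proof of results in Section 3}

\begin{proof}[Proof of Lemma \ref{lem:inst}]
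Using $\zeta^2+q^2=1$, we have
\[
\|Ax\|^2=\|x_0\|^2+(1+q^2)\sum_{0<j<t}\|x_j\|^2+\zeta^2\|x_t\|^2-2q\sum_{0<j<t}\la x_j,U_jx_{j-1}\ra-2q\la\zeta x_t,U_tx_{t-1}\ra.
\]
Apply $2|\la y,z\ra|\le\|y\|^2+\|z\|^2$ to each inner product. This bounds $\|Ax\|^2$ above and below by
\[
(1\pm q)\|x_0\|^2+(1\pm q)^2\sum_{0<j<t}\|x_j\|^2+\zeta^2(1\pm q)\|x_t\|^2.
\]
All of these coefficients lie in $[(1-q)^2,(1+q)^2]$, which proves the first claim.

The solution has blocks $q^jv_j/\zeta$ for $j<t$, and last block $q^tv_t/\zeta^2$. Hence $\|x_*\|=\zeta^{-2}$, and the last block alone gives
\[
\|x-x_*\|/\|x_*\|\ge\|\zeta^2x_t-q^tv_t\|.
\]
Now let $g_0,\dots,g_t$ be the blocks of $Ax-b$. Forward substitution gives
\[
\zeta^2x_t-q^tv_t=q^tU_t\cdots U_1g_0+\zeta\sum_{j=1}^tq^{t-j}U_t\cdots U_{j+1}g_j.
\]
The squares of the scalar coefficients sum to $q^{2t}+\zeta^2(1-q^{2t})/(1-q^2)=1$. By the Cauchy--Schwarz inequality, the norm of the right side is at most $\|Ax-b\|$. Since $\|b\|=1$, this completes the proof.
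\end{proof}

\end{document}
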